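# Independent sets in $K_r$-free graphs: the optimal dependence on $r$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_r$-free graph with $n$ vertices and average degree at most $d$ has an independent set of size at least $c\,\frac{n\log d}{d\log r}$, where $c>0$ is an absolute constant. The same bound holds for the average size of an independent set. It is sharp up to the value of $c$ for all $3\le r\le d$. This answers a question of Bansal, Gupta and Guruganesh. As consequences, we improve the Erdős–Szekeres bound on $R(r,k)$ by a factor $(C\log r/\log k)^{r-2}$, and we show that the Lovász theta function has integrality gap $\widetilde O(d/\log^2 d)$ on graphs of maximum degree $d$.

## 1. Introduction

Logarithms are natural. The letters $c$ and $C$, and all implied constants, denote positive absolute constants unless a dependence is indicated.

### 1.1 Previous results

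Let $\iota(r,d)$ be the infimum of $\alpha(G)/|V(G)|$ over all $K_r$-free graphs $G$ of average degree at most $d$.

Ajtai, Komlós and Szemerédi [2] proved that $\iota(3,d)=\Omega(\log d/d)$, and Shearer [19] obtained the leading constant $1-o(1)$. Under a maximum degree condition, Davies, Jenssen, Perkins and Roberts [9] proved Shearer's bound for the *average* size of an independent set. Davies, de Joannis de Verclos, Kang and Pirot [10] extended this to graphs with few triangles at each vertex.

Ajtai, Erdős, Komlós and Szemerédi [1] conjectured that $\iota(r,d)\ge c_r\log d/d$ for every fixed $r$. Shearer [20] came within a factor $\log\log d$ of this, and the conjecture was proved by OpenAI in 2026 [18]. Kang [14] refined the proof to give $c_r=\Omega(1/r)$. Davies, Dhawan, Methuku, Nguyen and Seo [8] obtained the same dependence on $r$ for fractional colourings.

These bounds do not improve on Turán's theorem once $r\ge\log d$. In that range the best bound is due to Bansal, Gupta and Guruganesh [5]. Together, the known results give
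$$
\iota(r,d)\ \ge\ \frac cd\,\max\left\{\frac{\log d}{r},\ \sqrt{\frac{\log d}{\log r}}\right\}.
$$

Bansal, Gupta and Guruganesh also showed that $\iota(r,d)=O\big(\frac{\log d}{d\log r}\big)$ when $\log d\le r\le d$, and they raised the question of a matching lower bound. Alon [3] had proved such a bound under the much stronger hypothesis that every neighbourhood is $(r-1)$-colourable.

### 1.2 New results

We determine $\iota(r,d)$ up to an absolute constant factor for all $3\le r\le d$.

**Theorem 1.** *Let $r\ge3$ and $d\ge2$. In every $K_r$-free graph with $n$ vertices and average degree at most $d$, a uniformly random independent set has expected size at least*
$$
c\,\frac{n\log d}{d\log r}.
$$

**Theorem 2.** *For all integers $3\le r\le d$ there is a $K_r$-free graph $G$ of maximum degree at most $d$ with*
$$
\alpha(G)\le C\,\frac{|V(G)|\log d}{d\log r}.
$$

Thus the best constant $c_r$ in the Ajtai–Erdős–Komlós–Szemerédi bound has order $1/\log r$, even if $d\to\infty$ with $r$ fixed. In particular, Shearer's constant $1-o(1)$, which holds when any fixed 3-colourable graph is forbidden [11], fails for large fixed cliques.

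Theorem 1 follows from an inequality for the partition function of the hard-core model that involves no degree assumption.

**Theorem 3.** *For each $r\ge3$ there is a number $\kappa$ with $2\le\kappa\le C\log r$ such that, for every $K_r$-free graph $G=(V,E)$ and all $\lambda,w\in(0,\infty)^V$,*
$$
\log\sum_{I\ \mathrm{independent}}\ \prod_{v\in I}\big(e^{\lambda_v}-1\big)\ \ge\ \sum_{v\in V}w_v\Big(1+\log\frac{\lambda_v}{w_v}\Big)-\kappa\sum_{uv\in E}w_uw_v .
$$

We give three consequences. The first allows some cliques to be present.

**Corollary 4.** *Let $r\ge3$ and $2\le f\le d$. Suppose that $G$ has $n$ vertices, average degree at most $d$, and at most $n(d/f)^{r-1}$ copies of $K_r$. Then a uniformly random independent set of $G$ has expected size at least $c\,\frac{n\log f}{d\log r}$.*

For $r=3$ this gives the occupancy bound of [10] up to a constant factor, using only the average degree and the total number of triangles.

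**Corollary 5.** *For all $3\le r\le k$, the Ramsey number $R(r,k)$ satisfies*
$$
R(r,k)\le\Big(\frac{C\log r}{\log k}\Big)^{r-2}\binom{k+r-2}{r-1}.
$$

The binomial coefficient is the bound of Erdős and Szekeres [12]. The method of [2] improves it by a factor of the form $(Cr/\log k)^{r-2}$, which is useful for $r\ll\log k$. For general $r\le k$, an improvement by a factor $e^{-cr}$ is known; see Morris [16]. Corollary 5 gives a saving that is superexponential in $r$ throughout the range $r=k^{o(1)}$. For large fixed $r$, it also replaces the constant $1+o(1)$ in the bound $R(r,k)\le(1+o(1))k^{r-1}/(\log k)^{r-2}$ of [15] by $r^{-(1-o(1))r}$.

**Corollary 6.** *Every graph $G$ of maximum degree at most $d$, where $d\ge3$, satisfies*
$$
\vartheta(G)\le C\,d\,\Big(\frac{\log\log d}{\log d}\Big)^{2}\alpha(G).
$$

The previous bound had exponent $3/2$ in place of $2$. It is due to [5], where it was also observed that a bound as in Theorem 1 would give this improvement. Up to the $\log\log d$ factors, Corollary 6 matches the $\Omega(d/\log^2d)$ Unique Games hardness of approximation [4].

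### 1.3 The method

The proof in [18] maximises an entropy-minus-edges functional, taken from Davies [7]. It shows that, at a maximiser, the weight of triangles is at most a constant times the weight of edges. This constant depends on $r$, and it is lost in the final bound. We arrange to lose only its logarithm.

We split the vertices into $r^{O(1)}$ parts and allow an arbitrary soft repulsion between any two vertices in different parts. In this larger family of models, we consider one that violates the desired inequality by as much as possible.

The first-order conditions at this model control its pair correlations. Combined with the Motzkin–Straus inequality, they show that the strongly repelling pairs between parts have density at most $r^{-C}$ in every set of weight at least one. Such pairs lie in very few triangles. A Shearer-type deletion step, applied to the partition function in the spirit of [6], then gives a contradiction. This argument is in Section 3.

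Section 2 proves the triangle estimate that we need. Its scheme, consisting of a cross-mass bound, nested sets and repeated vertex splitting, is that of [18]. We need polynomial constants and an extra gain for sparse sets of pairs, so we give a full proof. It uses ball growing in place of the random walks of [18].

## 2. Triangles in stable systems

A *system* $(V,w,A)$ consists of a finite set $V$, positive weights $(w_v)_{v\in V}$, and a symmetric matrix $A$ with entries in $[0,1]$ and zero diagonal. Its *support graph* has an edge $uv$ whenever $A_{uv}>0$.

For functions $f,g:V\to\mathbb R$ and any matrix $K$ indexed by $V$, write
$$
w(f)=\sum_vw_vf(v),\qquad K(f,g)=\sum_{u,v}w_uw_vK_{uv}f(u)g(v).
$$
We identify sets with their indicator functions. The degrees, the edge mass and the triangle mass are
$$
d_v=\sum_uw_uA_{uv},\qquad M=\sum_vw_vd_v,\qquad T=\sum_{u,v,y}w_uw_vw_yA_{uv}A_{uy}A_{vy}.
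$$
These sums run over ordered tuples. For a symmetric $0/1$ matrix $H$, let $T_H$ be the sum defining $T$ with the extra factor $H_{uv}$.

Put $h(x)=(1+x)\log(1+x)-x$, with $h(-1)=1$. A system is *stable* if
$$
w(h(\varphi))+\tfrac12A(\varphi,\varphi)\ge0\qquad\text{for all }\varphi:V\to[-1,\infty).
$$
The restriction of a stable system to a subset of $V$ is stable.

For $B\ge1$, a system is *$B$-dispersed* if, for all $x\ge1$ and all $X,Y\subseteq V$ with $w(Y)\le e^x$,
$$
A(X,Y)\le Bx\,w(X)+e^{-x}.
$$

**Lemma 7.** *Let $s\ge3$. A stable system with $K_s$-free support graph is $4s$-dispersed.*

*Proof.* Fix $x\ge 1$ and $Y$ with $w(Y)\le e^x$, and put $m=e^{2x}$. Let $g(v)=\sum_{y\in Y}w_yA_{vy}$ and $X_0=\{v:g(v)>4sx\}$. Since $g\le e^x$, it suffices to prove that $w(X_0)\le1/m$. Suppose that this fails.

Start with $S=X_0$. While some vertex of $S$ has a neighbourhood in $S$ (in the support graph) of weight greater than $w(S)/m$, replace $S$ by that neighbourhood. This happens at most $s-2$ times, because there is no $K_s$. At the end, $w(S)\ge m^{-(s-1)}$ and $A(S,S)\le w(S)^2/m$. Hence $f=\frac{m}{w(S)}1_S$ satisfies
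$$
w(f)=m,\qquad f\le m^s,\qquad A(f,f)\le m,\qquad A(f,Y)\ge4sxm.
$$

Take $\varphi=f-1_Y$. For $a\ge0$ we have $h(a)\le a\log(1+a)$ and $h(a-1)\le1+h(a)$. Therefore
$$
w(h(\varphi))\le w(Y)+m\log(1+m^s)\le m(2+2sx).
$$
Also $A(Y,Y)\le m$, so $\frac12A(\varphi,\varphi)\le m-4sxm$. The sum of these two bounds is $m(3-2sx)<0$, which contradicts stability. ∎

A *splitting* of $(V,w,A)$ is a system $(V',w',A')$ together with a map $\pi:V'\to V$ such that:

- $w'_{v'}=w_{\pi(v')}$ for all $v'\in V'$;
- each ordered pair $(u,v)$ has at most one preimage $(u',v')$ with $A'_{u'v'}>0$, and for this preimage $A'_{u'v'}=A_{uv}$.

A splitting of a splitting is a splitting. The nonzero terms of $M'$ and $T'$ map injectively to equal terms of $M$ and $T$, so $M'\le M$ and $T'\le T$. We say that the terms in the image *survive*. A splitting of a $B$-dispersed system is $B$-dispersed, because $A'(X,Y)\le A(\pi X,\pi Y)$ and $w(\pi X)\le w'(X)$ for all $X,Y\subseteq V'$.

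**Lemma 8.** *There is an absolute constant $L_0$ with the following property. Let $L\ge\max\{L_0,B^4\}$. Every $B$-dispersed system with all degrees at most $L$ has a splitting with all degrees at most $\sqrt L$ and*
$$
T-T'\le9L^{-1/8}(T+M).
$$

*Proof.* Put $\varepsilon=L^{-1/8}$ and $k=\lceil L^{1/6}\rceil$. For $v\in V$ define
$$
\mu_v(y)=w_yA_{vy},\qquad e_v(X,Y)=\sum_{y\in X,\,z\in Y}\mu_v(y)\mu_v(z)A_{yz},\qquad e_v(X)=e_v(X,X).
$$
Then $\mu_v(V)=d_v$, $\ e_v(X)\le\mu_v(X)^2$, and $\sum_vw_ve_v(V)=T$.

*Step 1: cutting neighbourhoods into pieces.* For each $v$, start with $Q=\{y:A_{vy}>0\}$. Call a nonempty set $P\subseteq Q$ *removable* if

- $|P|=1$ or $\mu_v(P)\le\sqrt L$; and
- $e_v(P,Q\setminus P)\le\varepsilon\big(e_v(P)+\mu_v(P)\big)$.

Remove such sets from $Q$ one at a time for as long as possible. Call them the *pieces at $v$*, and let $Q_v$ be the set that remains.

*Step 2: little remains.* We claim that, for every $u\in V$,
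$$
\sum_{v:\,u\in Q_v}w_vA_{uv}\le L^{-3/2}d_u. \tag{1}
$$
If $u\in Q_v$, then $\{u\}$ is not removable from $Q_v$, and so
$$
\sum_{y\in Q_v}\mu_v(y)A_{uy}>\varepsilon. \tag{2}
$$
In proving (1) we may therefore assume that $d_u>\varepsilon\ge1/L$.

Fix $u$. For $y\in V$ and $0\le j\le k$ put
$$
\gamma(y)=\sum_vw_vA_{uv}A_{vy},\qquad\theta_j=L^{-4j-2},\qquad Y_j=\{y:\gamma(y)\ge\theta_j\}.
$$
The sets $Y_j$ increase with $j$. Since $w(\gamma)\le d_uL$, we have $w(Y_j)\le d_uL/\theta_j$. We now identify two small sets of exceptional vertices $v$.

The first is $X_1=\{v:\mu_v(Y_k)>\sqrt L\}$. We have $w(Y_k)\le e^x$ for $x=(4k+4)\log L$. Since $B\le L^{1/4}$ and $L$ is large, $Bx\le\sqrt L/2$. Dispersion gives
$$
\sqrt L\,w(X_1)\le A(X_1,Y_k)\le\tfrac12\sqrt L\,w(X_1)+e^{-x}.
$$
Hence $w(X_1)\le L^{-3}\le d_uL^{-2}$.

The second is $X_2=\{v:\delta(v)>\varepsilon^2/4\}$, where
$$
\delta(v)=\sum_{y\notin Y_0}\mu_v(y)A_{uy}+\sum_{j=0}^{k-1}e_v(Y_j,V\setminus Y_{j+1}).
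$$
Summing over $v$ first, and using $A_{vy}\le1$ in the second term, we get
$$
\begin{aligned}
\sum_vw_vA_{uv}\delta(v)
&\le\sum_{y\notin Y_0}w_yA_{uy}\gamma(y)+\sum_{j<k}\ \sum_{y\in Y_j}\ \sum_{z\notin Y_{j+1}}w_yw_zA_{yz}\gamma(z)\\
&\le d_u\theta_0+\sum_{j<k}w(Y_j)L\theta_{j+1}\ \le\ (k+1)d_uL^{-2}.
\end{aligned}
$$
Thus, for large $L$,
$$
\sum_{v\in X_1\cup X_2}w_vA_{uv}\le\big(1+4(k+1)L^{1/4}\big)d_uL^{-2}\le L^{-3/2}d_u.
$$

To prove (1), it remains to show that $u\in Q_v$ implies $v\in X_1\cup X_2$. Suppose instead that $u\in Q_v$ and $v\notin X_1\cup X_2$. Put $P_j=Y_j\cap Q_v$. By (2), $\mu_v(P_0)\ge\varepsilon-\delta(v)\ge\varepsilon/2$. Therefore $\varepsilon/2\le\mu_v(P_j)\le\sqrt L$ for all $j\le k$. As $P_j$ is not removable from $Q_v$, for $j<k$ we have
$$
e_v(P_{j+1})\ge e_v(P_j)+e_v(P_j,Q_v\setminus P_j)-\delta(v)\ge(1+\varepsilon)e_v(P_j)+\varepsilon^2/4.
$$
Hence $e_v(P_k)\ge(1+\varepsilon)^{k-1}\varepsilon^2/4$. This exceeds $L$ when $L$ is large, since $\varepsilon k\ge L^{1/24}$. But $e_v(P_k)\le\mu_v(P_k)^2\le L$. This contradiction proves (1).

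Multiplying (1) by $w_u$ and summing gives $\sum_vw_v\mu_v(Q_v)\le L^{-3/2}M$. Since $e_v(Q_v)\le L\mu_v(Q_v)$, it follows that
$$
\sum_vw_ve_v(Q_v)\le\varepsilon M. \tag{3}
$$

*Step 3: the splitting.* Let $V'$ consist of the pairs $(v,P)$ in which $P$ is a piece at $v$ with $\mu_v(P)\le\sqrt L$. Let $\pi(v,P)=v$, and give $(v,P)$ weight $w_v$. Set $A'_{(v,P),(u,P')}=A_{uv}$ if $u\in P$ and $v\in P'$, and set it to zero otherwise. This is a splitting with all degrees at most $\sqrt L$.

A nonzero term of $T$ survives if, at each of its three vertices, the other two lie in a common piece. Indeed, such a piece is not a singleton, so it has mass at most $\sqrt L$. By the definition of a removable set and by (3), the terms that fail this condition at their first vertex have total mass at most
$$
\sum_vw_v\Big(2\varepsilon\big(e_v(V)+d_v\big)+e_v(Q_v)\Big)\le3\varepsilon(T+M).
$$
The same bound holds at the second and third vertices. ∎

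**Proposition 9.** *There is an absolute constant $C_0\ge1$ with the following property. Let $(V,w,A)$ be $B$-dispersed, let $0<\eta\le1$, and let $H$ be a symmetric $0/1$ matrix such that*
$$
H(f,f)\le\eta\big(w(f)^2+w(f)\big)\qquad\text{for all }f:V\to[0,1]. \tag{4}
$$
*Then $T_H\le C_0B^5\eta^{1/5}M$. In particular, taking $H\equiv1$ and $\eta=1$ gives $T\le C_0B^5M$.*

*Proof.* Enlarge $L_0$ so that $9\sum_{i\ge1}L^{-2^i/8}\le10L^{-1/4}\le\frac12$ for all $L\ge L_0$. Put $L_1=L_0B^4$.

Let $L\ge L_1$, and choose $i\ge1$ such that all degrees are at most $L^{2^i}$. Apply Lemma 8 successively with the degree bounds $L^{2^i},L^{2^{i-1}},\dots,L^2$. This yields a splitting with all degrees at most $L$ and
$$
T-T'\le10L^{-1/4}(T+M).
$$
The degree bound gives $T'\le LM'\le LM$. Taking $L=L_1$, we get $T\le L_1M+\frac12(T+M)$, and so $T+M\le4L_1M$.

Now take any $L\ge L_1$ and the corresponding splitting. For $y'\in V'$ define $f_{y'}(u)=\sum_{u'\in\pi^{-1}(u)}A'_{y'u'}$. At most one summand is nonzero, so $f_{y'}$ maps $V$ to $[0,1]$. Moreover $w(f_{y'})=d'_{y'}\le L$. By (4), the surviving terms of $T_H$ have total mass at most
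$$
\sum_{y'}w'_{y'}H(f_{y'},f_{y'})\le\eta(L+1)M'\le2\eta LM.
$$
Adding the terms that do not survive, we obtain
$$
T_H\le\big(2\eta L+40L_1L^{-1/4}\big)M.
$$

If $\eta^{-4/5}\ge L_1$, take $L=\eta^{-4/5}$ to get $T_H\le42L_1\eta^{1/5}M$. Otherwise $T_H\le T\le4L_1M\le4L_1^{5/4}\eta^{1/5}M$. Thus $C_0=42L_0^{5/4}$ suffices. ∎

## 3. Proof of Theorem 3

We use the Motzkin–Straus inequality [17] in the following form. If $(x_u)$ are nonnegative weights on the vertices of a $K_r$-free graph, then
$$
\Big(\sum_ux_u\Big)^2\le(r-1)\sum_{(u,u'):\ uu'\notin E}x_ux_{u'}. \tag{5}
$$
The sum on the right is over ordered pairs and includes those with $u=u'$.

### 3.1 A family of soft models

Set
$$
q=\lceil2C_0(4r)^5\rceil,\qquad\tau=q^{-43},\qquad\psi(t)=4\log\frac{1+\tau}{t+\tau}=\int_t^1\frac{4\,ds}{s+\tau}\quad(0\le t\le1).
$$
The function $\psi$ is decreasing and vanishes only at $t=1$. Since $q\ge2\cdot12^5$, it satisfies
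$$
\psi(0)\le176\log q\le q,\qquad\psi(t)\ge2\log\frac1t\ \ \text{for }t\ge\tau,\qquad\psi(t)\ge2\ \ \text{for }t\le\tau. \tag{6}
$$

Let $G=(V,E)$ be $K_r$-free, and fix a partition $V=V_1\cup\dots\cup V_q$, with empty parts allowed. An *inner edge* is an edge of $G$ inside a part. A *cross pair* is a pair of vertices in different parts, whether or not they are adjacent. Define symmetric matrices $t$ and $J$ as follows.

| Pair $uv$ | $t_{uv}$ | $J_{uv}$ |
|---|---|---|
| cross pair | a free parameter in $[0,1]$ | $\psi(t_{uv})$ |
| inner edge | $0$ | $q$ |
| any other pair, including $u=v$ | $1$ | $0$ |

For $\lambda\in[0,\infty)^V$, and with the convention $0^0=1$, define
$$
Z(\lambda,t)=\sum_{\sigma\in\mathbb Z_{\ge0}^V}\ \prod_v\frac{\lambda_v^{\sigma_v}}{\sigma_v!}\prod_{\{u,v\}:\,u\ne v}t_{uv}^{\sigma_u\sigma_v}.
$$
Define also
$$
\Phi(\lambda,t,w)=\sum_vw_v\Big(1+\log\frac{\lambda_v}{w_v}\Big)-\frac12\sum_{u,v}J_{uv}w_uw_v,\qquad F(\lambda,t)=\max_w\Phi(\lambda,t,w).
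$$
The maximum is over all $w\ge0$ that vanish wherever $\lambda$ does, and terms with $w_v=0$ are zero.

The function $\Phi$ decreases in $w_v$ for $w_v>\lambda_v$. We may therefore restrict the maximum to $w_v=\lambda_vp_v$ with $p\in[0,1]^V$. Since $\Phi$ is continuous in $(\lambda,t,p)$, the maximum is attained and $F$ is continuous. The series for $Z$ and its termwise derivatives converge uniformly for bounded $\lambda$. So $Z$ is continuously differentiable, with one-sided derivatives on the boundary.

**Proposition 10.** *For all $\lambda$ and $t$ we have $\log Z(\lambda,t)\ge F(\lambda,t)$.*

*Proof of Theorem 3 from Proposition 10.* On cross pairs, set $t_{uv}=0$ if $uv\in E$ and $t_{uv}=1$ otherwise. Grouping the vectors $\sigma$ by their support gives
$$
Z(\lambda,t)=\sum_{I\text{ independent}}\ \prod_{v\in I}(e^{\lambda_v}-1).
$$
Now assign the vertices to parts independently and uniformly at random. Non-edges have $J_{uv}=0$. An edge is inner with probability $1/q$, so it satisfies $\mathbb EJ_{uv}\le1+\psi(0)$. Averaging the inequality $\log Z\ge\Phi(\lambda,t,w)$ proves Theorem 3 with $\kappa=1+176\log q$. ∎

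### 3.2 Proof of Proposition 10

Suppose that $F-\log Z$ is positive at some point $(\lambda^0,t^0)$. Choose $(\lambda,t)$ to maximise $F-\log Z$ over the compact set on which $0\le\lambda\le\lambda^0$ and the free entries of $t$ lie in $[0,1]$. Vertices with $\lambda_v=0$ affect neither $F$ nor $Z$, so we delete them.

Let $w$ attain $F(\lambda,t)$. Every $w_v$ is positive, since $\partial\Phi/\partial w_v\to+\infty$ as $w_v\to0$. Stationarity gives
$$
\log\frac{\lambda_v}{w_v}=\ell_v,\qquad\text{where }\ell_v=\sum_uJ_{uv}w_u. \tag{7}
$$
We use the notation of Section 2 with the weights $w$. Substituting (7) into $\Phi$ and expanding gives, for every $\varphi:V\to[-1,\infty)$,
$$
0\le F(\lambda,t)-\Phi\big(\lambda,t,(1+\varphi)w\big)=w(h(\varphi))+\tfrac12J(\varphi,\varphi). \tag{8}
$$

Let $\sigma$ be random, with probability proportional to its term in $Z(\lambda,t)$. Put
$$
\xi_u=\xi_u(\sigma)=\lambda_u\prod_yt_{uy}^{\sigma_y}.
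$$
Write $\mathbf e_u$ for the unit vector at $u$. Comparing the terms of $\sigma$ and $\sigma+\mathbf e_u$ shows that, for every nonnegative function $g$,
$$
\mathbb E[\sigma_ug(\sigma)]=\mathbb E[\xi_u\,g(\sigma+\mathbf e_u)],\qquad\text{and}\qquad\xi_v(\sigma+\mathbf e_u)=t_{uv}\,\xi_v(\sigma). \tag{9}
$$
For a cross pair $uv$ we have
$$
\mathbb E[\sigma_u\sigma_v]=t_{uv}\,\mathbb E[\xi_u\xi_v],\qquad\frac{\partial\log Z}{\partial t_{uv}}=\mathbb E[\xi_u\xi_v].
$$
The first identity follows from (9). The second follows from the first when $t_{uv}>0$, and by continuity when $t_{uv}=0$.

**Step 1: first-order conditions.** Keep $w$ fixed. We have $\Phi\le F$, with equality at the chosen point. So no feasible small change of $(\lambda,t)$ increases $\Phi-\log Z$.

We may decrease $\lambda_v$, and $\lambda_v\,\partial(\Phi-\log Z)/\partial\lambda_v=w_v-\mathbb E\sigma_v$. Hence
$$
\mathbb E\sigma_v\le w_v. \tag{10}
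$$

For a cross pair,
$$
\frac{\partial(\Phi-\log Z)}{\partial t_{uv}}=\frac{4w_uw_v}{t_{uv}+\tau}-\mathbb E[\xi_u\xi_v].
$$
This derivative is nonnegative if $t_{uv}>0$. If $t_{uv}=0$, then $\mathbb E[\sigma_u\sigma_v]=0$. In either case,
$$
\mathbb E[\sigma_u\sigma_v]\le4w_uw_v\qquad\text{for every cross pair }uv. \tag{11}
$$

Call a cross pair *hard* if $t_{uv}\le\tau$, and let $H$ be the $0/1$ matrix of hard pairs. The derivative above is nonpositive if $t_{uv}<1$. Therefore
$$
\mathbb E[\xi_u\xi_v]\ge\frac2\tau\,w_uw_v\qquad\text{for every hard pair }uv. \tag{12}
$$

**Step 2: hard pairs are sparse everywhere.** Let $X\subseteq V_a$ and $Y\subseteq V_b$, where $a\ne b$. Put
$$
N=\sum_{u\in X}\sigma_u,\qquad N'=\sum_{v\in Y}\sigma_v,\qquad\xi_X=\sum_{u\in X}\xi_u,\qquad\xi_Y=\sum_{v\in Y}\xi_v.
$$
Inside $X$, the entry $t_{uu'}$ is the indicator of $uu'\notin E$. Applying (5), and then (9) twice, gives
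$$
\begin{aligned}
\mathbb E\Big[\xi_X^2\,\frac{N'+1}{N+1}\Big]
&\le r\sum_{u,u'\in X}\mathbb E\Big[\xi_u\xi_{u'}t_{uu'}\,\frac{N'+1}{N+1}\Big]\\
&=r\,\mathbb E\Big[1_{\{N\ge2\}}\,N(N-1)\,\frac{N'+1}{N-1}\Big]\ \le\ r\,\mathbb E[N(N'+1)].
\end{aligned}
$$
The same holds with the roles of $X$ and $Y$ exchanged. By the AM–GM inequality,
$$
2\xi_X\xi_Y\le\xi_X^2\,\frac{N'+1}{N+1}+\xi_Y^2\,\frac{N+1}{N'+1}.
$$
Combining these bounds with (10), (11) and (12), we obtain
$$
\frac4\tau H(X,Y)\le2\,\mathbb E[\xi_X\xi_Y]\le r\,\mathbb E[2NN'+N+N']\le r\big(8w(X)w(Y)+w(X)+w(Y)\big).
$$

Now let $f:V\to[0,1]$, and form a random set containing each $v$ independently with probability $f(v)$. Apply the last inequality to its intersections with $V_a$ and $V_b$, which are independent. Take expectations and sum over ordered pairs $a\ne b$. Since $2r\le q$, this gives
$$
H(f,f)\le r\tau\Big(2w(f)^2+\frac q2\,w(f)\Big)\le q^2\tau\big(w(f)^2+w(f)\big). \tag{13}
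$$

**Step 3: deleting a neighbourhood.** Fix $v$, and define $\lambda'_u=\lambda_ut_{uv}$ for all $u$. By (9),
$$
\mathbb E\sigma_v=\mathbb E\xi_v=\lambda_v\,\frac{Z(\lambda',t)}{Z(\lambda,t)}.
$$
The point $(\lambda',t)$ is feasible, since $\lambda'\le\lambda$. So maximality, (10) and (7) give
$$
F(\lambda,t)-F(\lambda',t)\ge\log\frac{Z(\lambda,t)}{Z(\lambda',t)}=\log\frac{\lambda_v}{\mathbb E\sigma_v}\ge\ell_v. \tag{14}
$$

Let $D_v=\{u:t_{uv}\le\tau\}$. This is the set of vertices joined to $v$ by an inner edge or a hard pair. We bound $F(\lambda',t)$ from below by evaluating $\Phi$ at $w1_{V\setminus D_v}$. Using (8) with $\varphi=-1_{D_v}$, and then (6), we get
$$
\begin{aligned}
F(\lambda,t)-F(\lambda',t)
&\le w(D_v)+\tfrac12J(D_v,D_v)+\sum_{u\notin D_v}w_u\log\frac1{t_{uv}}\\
&\le\tfrac12\ell_v+\tfrac12J(D_v,D_v).
\end{aligned}
$$
Together with (14), this shows that
$$
J(D_v,D_v)\ge\ell_v\qquad\text{for every }v. \tag{15}
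$$

**Step 4: counting triangles.** Consider the system $(V,\hat w,A)$ with $\hat w=qw$ and $A=J/q$. Its entries lie in $[0,1]$ by (6), and its degrees are the numbers $\ell_v$. Multiplying (8) by $q$ shows that it is stable. From now on, $M$ and $T_H$ refer to this system. Multiplying (15) by $q\hat w_v$ and summing over $v$ gives
$$
qM\le\sum_v\ \sum_{y,z\in D_v}\hat w_v\hat w_y\hat w_zA_{yz}. \tag{16}
$$

First consider the terms in which both $vy$ and $vz$ are inner edges. Then $v,y,z$ lie in one part, and $A_{vy}=A_{vz}=1$. The restriction of the system to a part is stable and has $K_r$-free support graph. Apply Lemma 7 and Proposition 9 to each part. These terms then sum to at most
$$
C_0(4r)^5M\le qM/2.
$$

In every other term, at least one of $vy$ and $vz$ is hard. Also $A_{vy},A_{vz}\ge1/q$ by (6). So these terms sum to at most $2q^2T_H$.

A clique in the support graph of $A$ has at most $r-1$ vertices in each part. By Lemma 7, the whole system is therefore $4qr$-dispersed. By (13), condition (4) holds for the weights $\hat w$ with $\eta=q^3\tau=q^{-40}$. Proposition 9 now gives
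$$
2q^2T_H\le2q^2\cdot C_0(4r)^5q^5\cdot q^{-8}M\le M.
$$

Thus (16) implies $qM\le qM/2+M$, which forces $M=0$. Then $J=0$, so every entry of $t$ equals $1$. In that case $\log Z(\lambda,t)=\sum_v\lambda_v=F(\lambda,t)$. This contradicts $F-\log Z>0$. ∎

## 4. Consequences

**Proof of Corollary 4 and Theorem 1.** Theorem 1 is contained in the case $f=d$ of Corollary 4, so we prove the corollary.

Put $p=f/(2d)$, and let $S$ contain each vertex independently with probability $p$. Delete one vertex from each copy of $K_r$ in $G[S]$, and call the remaining $K_r$-free induced subgraph $G'$. Then
$$
\mathbb E|V(G')|\ge np-p^rn(d/f)^{r-1}\ge\tfrac34np,\qquad\mathbb E|E(G')|\le\tfrac12p^2nd=\tfrac14npf.
$$

Let $x=(\log f)/(2\kappa f)$ and $\ell=\log(1/x)$. Since $\log f\le\sqrt f$ and $\kappa\ge2$, we have $\ell\ge1+\frac12\log f$. Apply Theorem 3 to $G'$ with $\lambda\equiv\log2$ and $w\equiv x$. As $1+\log\log2>0$, the number $i(G')$ of independent sets of $G'$ satisfies
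$$
\mathbb E\log i(G')\ge\tfrac34np\,x\ell-\tfrac14\kappa x^2npf=npx\Big(\tfrac34\ell-\tfrac18\log f\Big)\ge\tfrac12npx\ell.
$$
Let $Z_G(p)=\sum_Ip^{|I|}$, summed over the independent sets of $G$. Then $Z_G(p)=\mathbb E\,i(G[S])\ge\mathbb E\,i(G')$. By Jensen's inequality, $\log Z_G(p)\ge\frac12npx\ell$.

Draw an independent set $\mathbf I$ with probability proportional to $p^{|\mathbf I|}$, and put $\rho=\mathbb E|\mathbf I|/n$. By subadditivity and concavity of entropy, the entropy of $\mathbf I$ is at most $n\rho\log(e/\rho)$. This entropy equals $\log Z_G(p)-n\rho\log p$. Hence
$$
\rho\log(ep/\rho)\ge\tfrac12px\ell.
$$
The left side is increasing in $\rho$ on $(0,p]$. At $\rho=px/10$ it equals $\frac{px}{10}(1+\log10+\ell)$, which is less than $\frac12px\ell$ because $\ell\ge1$. Therefore
$$
\rho>\frac{px}{10}=\frac{\log f}{40\kappa d}.
$$

Finally, $\mathbb E|\mathbf I|$ is nondecreasing in $p$, since its derivative with respect to $\log p$ is $\operatorname{Var}|\mathbf I|$. So the same lower bound holds at $p=1$, which is the uniform distribution. ∎

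**Proof of Corollary 5.** If $r>\sqrt k$, the claim follows from the Erdős–Szekeres bound, provided that $C\ge2$. So assume that $r\le\sqrt k$. Let $c\le1$ be the constant in Theorem 1, and put
$$
a=\frac{8\log r}{c\log k},\qquad N_j=\frac{a^{j-2}k^{j-1}}{(j-1)!}\quad(2\le j\le r).
$$
Since $\log k\le4k^{1/4}$, we have $ak/r\ge k^{1/4}$.

We show by induction on $j\le r$ that a $K_j$-free graph $G$ with $\alpha(G)<k$ has at most $N_j$ vertices. This is clear for $j=2$. For $j\ge3$, apply the induction hypothesis to the neighbourhoods. It shows that the maximum degree is at most $d=N_{j-1}$, where
$$
d\ge k\,(ak/r)^{j-3}\ge\max\{2,\,k^{(j-1)/8}\}.
$$
The graph $G$ is also $K_r$-free, so Theorem 1 gives
$$
|V(G)|\le\frac{kd\log r}{c\log d}\le\frac{akd}{j-1}=N_j.
$$
This completes the induction. Hence $R(r,k)\le N_r+1\le2N_r$. The result follows because $k^{r-1}/(r-1)!\le\binom{k+r-2}{r-1}$. ∎

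**Proof of Corollary 6.** We follow the reduction in [5], and we may assume that $d$ is large.

The number $\vartheta(G)$ is the maximum of $\sum_vx_v$ over a unit vector $z_0$ and vectors $z_v$ such that $x_v=\|z_v\|^2=\langle z_0,z_v\rangle$ and $\langle z_u,z_v\rangle=0$ for $uv\in E$. Fix an optimal solution. By Bessel's inequality, the values $x_v$ sum to at most $1$ on every clique.

We use Halperin's theorem [13], in the form stated in [5, Section 2]: for $0\le\eta\le\frac12$,
$$
\alpha(G)=\Omega\Big(\frac{d^{2\eta}}{d\sqrt{\log d}}\ \big|\{v:x_v\ge\eta\}\big|\Big).
$$
Take $\eta=2\log\log d/\log d$, and split $\sum_vx_v$ into three parts.

- The vertices with $x_v\ge\eta$ contribute $O\big(d\,\alpha(G)/(\log d)^{7/2}\big)$, by Halperin's theorem and $x_v\le1$.
- The vertices with $x_v\le1/\log^2d$ contribute at most $(d+1)\alpha(G)/\log^2d$, since $|V(G)|\le(d+1)\alpha(G)$.
- The remaining vertices induce a $K_r$-free graph for $r=\lceil\log^2d\rceil$. By Theorem 1 there are $O\big(d\,\alpha(G)\log\log d/\log d\big)$ of them. Each contributes at most $\eta$.

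Adding the three contributions proves the corollary. ∎

## 5. Proof of Theorem 2

We superimpose random disjoint unions of complete multipartite graphs. Constructions of this general kind are familiar from the Erdős–Rogers problem.

For bounded $d$ the statement is trivial, so let $d$ be large. Put
$$
s=\min\{r-1,\lfloor\sqrt d\rfloor\},\qquad m=\Big\lceil\frac{4\log d}{\log s}\Big\rceil,\qquad b=\Big\lfloor\frac d{ms}\Big\rfloor.
$$
Then $s\ge2$, $\ \log s\ge\frac13\log r$, and $d/(2m)\le sb\le d/m$.

Let $n$ be a large multiple of $sb$. A *layer* is a uniformly random partition of $[n]$ into blocks of size $sb$, with each block divided into $s$ cells of size $b$. Two vertices are adjacent in the layer if they lie in different cells of the same block. Let $G$ be the union of $m$ independent layers. Its maximum degree is at most $msb\le d$.

*Independent sets.* Put $k=2n/(sb)$, so that a layer has $k/2$ blocks. A set is independent in a layer exactly when it meets at most one cell of each block. There are $s^{k/2}$ ways to select one cell from each block. A fixed $k$-set lies in the selected cells with probability at most $s^{-k}$. Hence the expected number of independent $k$-sets in $G$ is at most
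$$
\binom nk s^{-mk/2}\le\Big(\frac{esb}2\cdot d^{-2}\Big)^k\le\Big(\frac e{2d}\Big)^k.
$$
This tends to $0$ as $n\to\infty$.

*Cliques.* Call a triple of vertices *bad* if its three pairs can be assigned to layers, not all to the same layer, so that each pair lies within a block of its layer. In a given layer, a fixed pair lies within a block with probability $O_d(n^{-1})$. A fixed triple does so with probability $O_d(n^{-2})$. By independence of the layers, a triple is bad with probability $O_d(n^{-3})$. So the expected number of bad triples is $O_d(1)$.

For large $n$, we can therefore choose the layers so that $\alpha(G)<k$ and there are at most $n/3$ bad triples. Delete one vertex from each bad triple, and call the remaining graph $G'$.

Assign each edge of $G'$ to a layer containing it. The three edges of any triangle of $G'$ receive the same layer, and hence so do all the edges of any clique. A clique of $G'$ therefore has at most $s\le r-1$ vertices. Finally,
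$$
\frac{\alpha(G')}{|V(G')|}\le\frac3{sb}\le\frac{6m}d\le\frac{90\log d}{d\log r}.
$$
This proves Theorem 2. ∎

## 6. Open questions

The proof of Theorem 3 uses an extremal model and does not give an efficient algorithm. It also does not give the corresponding colouring bound. It is natural to conjecture that $K_r$-free graphs of maximum degree $\Delta$ have chromatic number $O(\Delta\log r/\log\Delta)$. By Theorem 2 this would be best possible for all $3\le r\le\Delta$, even for the fractional chromatic number.

## References

1. M. Ajtai, P. Erdős, J. Komlós, E. Szemerédi, On Turán's theorem for sparse graphs, *Combinatorica* 1 (1981).
2. M. Ajtai, J. Komlós, E. Szemerédi, A note on Ramsey numbers, *J. Combin. Theory Ser. A* 29 (1980).
3. N. Alon, Independence numbers of locally sparse graphs and a Ramsey type problem, *Random Structures Algorithms* 9 (1996).
4. P. Austrin, S. Khot, M. Safra, Inapproximability of vertex cover and independent set in bounded degree graphs, *Theory of Computing* 7 (2011).
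5. N. Bansal, A. Gupta, G. Guruganesh, On the Lovász theta function for independent sets in sparse graphs, *SIAM J. Comput.* 47 (2018); arXiv:1504.04767.
6. P. Buys, J. van den Heuvel, R. J. Kang, Triangle-free graphs with the fewest independent sets, preprint, 2025.
7. E. Davies, Random independent sets and local sparsity, arXiv:2609.04654.
8. E. Davies, A. Dhawan, A. Methuku, H. Nguyen, J. Seo, Fractional colorings of $K_r$-free graphs with local demands, arXiv:2611.04297.
9. E. Davies, M. Jenssen, W. Perkins, B. Roberts, On the average size of independent sets in triangle-free graphs, *Proc. Amer. Math. Soc.* 146 (2018).
10. E. Davies, R. de Joannis de Verclos, R. J. Kang, F. Pirot, Occupancy fraction, fractional colouring, and triangle fraction, *J. Graph Theory* 97 (2021).
11. A. Dhawan, O. Janzer, A. Methuku, Independent sets and colorings of $K_{t,t,t}$-free graphs, arXiv:2511.17191.
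12. P. Erdős, G. Szekeres, A combinatorial problem in geometry, *Compositio Math.* 2 (1935).
13. E. Halperin, Improved approximation algorithms for the vertex cover problem in graphs and hypergraphs, *SIAM J. Comput.* 31 (2002).
14. Kang, 2026; result as reported in [8, Section 1.1].
15. Y. Li, C. C. Rousseau, W. Zang, Asymptotic upper bounds for Ramsey functions, *Graphs Combin.* 17 (2001).
16. R. Morris, Some recent results in Ramsey theory, arXiv:2601.05221.
17. T. S. Motzkin, E. G. Straus, Maxima for graphs and a new proof of a theorem of Turán, *Canad. J. Math.* 17 (1965).
18. OpenAI, A logarithmic independence bound for clique-free graphs, preprint, 25 September 2026, github.com/openai/math.
19. J. B. Shearer, A note on the independence number of triangle-free graphs, *Discrete Math.* 46 (1983).
20. J. B. Shearer, On the independence number of sparse graphs, *Random Structures Algorithms* 7 (1995).
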